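# Stability and mixing estimates for the continuity equation with planar BV vector fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a stability estimate for the two-dimensional continuity equation with divergence-free vector fields of bounded variation. An $L^1$ perturbation of size $r$ of the vector field changes the solution by $O(|\log r|^{-\theta})$ in $W^{-1,1}$, for every $\theta<6/11$. The same argument shows that mixing to scale $\varepsilon$ in Bressan's problem costs at least $c|\log\varepsilon|^{\theta}$. The proof is Lagrangian and does not use renormalized solutions.

## 1 Introduction

A smooth divergence-free vector field $u$ on $[0,T]\times\mathbb T^2$ has a measure-preserving flow $\phi_t$, and the Cauchy problem
$$\partial_t\rho+\nabla\cdot(u\rho)=0,\qquad \rho(0,\cdot)=\bar\rho \tag{1}$$
is solved by $\rho(t)=\bar\rho\circ\phi_t^{-1}$. By the work of DiPerna and Lions [8] and Ambrosio [2], bounded distributional solutions remain unique and stable if $u$ is only in $L^1(W^{1,1})$ or $L^1(BV)$. These results come without rates. For $u\in L^1(W^{1,p})$ with $p>1$, Crippa and De Lellis [7] showed that a perturbation of size $r$ of the vector field moves the flow by $O(1/|\log r|)$, and Seis [12] proved the corresponding estimate for (1). Both arguments need the boundedness of the maximal operator. For $p=1$, an idea of Jabin [11] gives a modulus that depends on the equi-integrability of $\nabla u$, and so says nothing about $BV$.

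As noted in [12], this endpoint is tied to a problem of Bressan [5]. Let $\Sigma\subset\mathbb T^2$ be a horizontal or vertical strip of width $1/2$, and fix $0<\kappa_0<1/2$. The flow *mixes to scale $\varepsilon$* if $\phi_T(\Sigma)$ fills a fraction between $\kappa_0$ and $1-\kappa_0$ of every ball of radius $\varepsilon$. Bressan conjectured that the cost
$$\|\nabla u\|_1:=\int_0^T|Du(t,\cdot)|(\mathbb T^2)\,dt$$
must then be at least $c|\log\varepsilon|$. This is true if the gradient is measured in $L^p$ with $p>1$ [7] or in the Hardy space [9], and it is true for shear flows [6]. Bou-Rabee and Cooperman [4] recently disproved the conjecture with a flow of cost $O(|\log\varepsilon|/\log|\log\varepsilon|)$. In the other direction, Huysmans and Said [10] bounded the mixing scale of general $BV$ fields from below by the reciprocal of a tower of exponentials.

We show that in two dimensions both the stability modulus and the mixing cost are controlled by a power of the logarithm. Below, $W^{-1,1}$ denotes the dual of $W^{1,\infty}$.

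**Theorem 1 (Stability).** *Let $0<\theta<6/11$. Let $u_1\in L^1((0,T);BV(\mathbb T^2))$ and $u_2\in L^1((0,T)\times\mathbb T^2)$ be divergence-free, with $\|u_1-u_2\|_{L^1(L^1)}\le r\le1/4$. Let $\rho_1,\rho_2$ be corresponding distributional solutions of (1) with the same initial datum and $|\rho_i|\le1$. Then*
$$\|\rho_1-\rho_2\|_{L^\infty(W^{-1,1})}\le C_\theta\,\frac{1+\|\nabla u_1\|_1}{|\log r|^{\theta}} .$$
*The same bound holds for $\sup_t\int|\phi^1_t-\phi^2_t|\,dx$, whenever $\phi^1,\phi^2$ are measure-preserving flows of $u_1,u_2$.*

Letting $r\to0$ recovers Ambrosio's uniqueness theorem in this setting.

**Theorem 2 (Mixing).** *Let $0<\theta<6/11$. There are $c,\varepsilon_0>0$, depending only on $\theta$ and $\kappa_0$, such that every smooth divergence-free vector field that mixes to a scale $\varepsilon\le\varepsilon_0$ satisfies*
$$\|\nabla u\|_1\ge c\,|\log\varepsilon|^{\theta}.$$

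Thus, if $\|\nabla u(t)\|_{L^1}\le1$, the mixing scale at time $t$ is at least $\exp(-C_\beta(1+t)^\beta)$ for every $\beta>11/6$. We do not claim that $6/11$ is optimal. The proof uses both the dimension and exact incompressibility.

The obstacle, which the construction in [4] exploits, is that one shear can work at many scales at once. Call $\iint_U|\nabla u|$ the *strain* in a space-time set $U$, and suppose that the total strain is of order $M$. We give every particle of $\Sigma$ a budget $M$ and charge the strain to the nearest particles that can still pay. The strain charged across distances in a given range of scales is summable over disjoint ranges. So is the defect in Jensen's inequality for $\nabla u$. Among $M^{3/2}$ ranges there is therefore one in which both are of order $M^{-1/2}$.

In that range, a region can be deformed only if particles of $\Sigma$ enter it, and too few of them can enter an undeformed region. An empty ball can then be invaded only along a thin front, which exhausts the budgets of the particles in it. If the range contains more than $M^{1/3}$ scales, then at one of them the strain beside the front is too weak to bring in new particles. Hence $M^{3/2+1/3}=M^{11/6}$ scales cannot be crossed.

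Pigeonholing differences of norms of mollified gradients is an idea of Huysmans and Said [10]. The rigidity estimates we draw from it play the role of Alberti's rank-one theorem [1] in Ambrosio's theory. Estimate (12) below is a version with cones of the Lipschitz estimate in [7].

Section 2 collects the consequences of near-equality in Jensen's inequality. The theorems are proved in Section 3.

## 2 Jensen gaps

We write $\bar f_B$ for the mean of $f$ over $B$, and $\varphi_\varrho$ for a standard even mollifier supported in $B_\varrho$. For a $2\times2$ matrix $A$ with rows $A^1,A^2$, let $\|A\|_*$ be the sum of its singular values, and set
$$\Psi(A)=\|A\|_*+|A^1|+|A^2|.$$
The *Jensen gap* of a matrix field with respect to a weight $\chi\ge0$ is
$$J(A;\chi)=\int\chi\,\Psi(A)-\Psi\Big(\int\chi A\Big),$$
and $J(A;B)=J(A;1_B)$. By the triangle inequality, the gap is nonnegative, increases with $\chi$, and dominates the gap of each summand of $\Psi$. In particular, if $n_i$ is a unit vector in the direction of $\int_B\nabla v_i$, then
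$$\sum_{i=1,2}\int_B\big(|\nabla v_i|-n_i\cdot\nabla v_i\big)\le J(\nabla v;B). \tag{2}$$

A function with a small gap has no large bumps, and its gradient is spread along straight lines.

**Lemma 1.** *Let $f$ be smooth, $n$ a unit vector, and $g=|\nabla f|-n\cdot\nabla f$.*

*(a) If $B$ is a unit ball and $\sigma=\int_B|\nabla f|$, then*
$$\big\|(|f-\bar f_B|-C\sigma)_+\big\|_{L^2(\frac34B)}\lesssim\int_Bg .$$

*(b) Let $n=e_2$, $\ell\ge1$ and $S=[0,\ell]\times[-2,2]$. For every unit interval $I\subset[0,\ell]$ and every $s\in[0,\ell]$,*
$$\int_{I\times[-1,1]}|\nabla f|\lesssim\int_{-2}^2|\nabla f(s,h)|\,dh+\ell\int_Sg .$$

*Proof.* (a) By Poincaré's inequality and Fubini's theorem, $|f-\bar f_B|\le C\sigma$ on some concentric circle of radius between $3/4$ and $1$. Let $F=(f-\bar f_B-C\sigma)_+$ inside this circle and $F=0$ outside. Since $\int\nabla F=0$, we have $\int|\nabla F|=\int_{\{F>0\}}g$. Apply Sobolev's inequality, and argue likewise for $-f$.

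(b) Put $\zeta(h)=\min\{1,(2-|h|)_+\}$, $\Gamma=\int_Sg$, and
$$\mu(s)=\int\zeta^2\partial_2f\,dh,\qquad \nu(s)=\int\zeta^2|\nabla f|\,dh .$$
Then $\int_{I'}\nu\le|I'|\max\mu+\Gamma$ for every interval $I'\subset[0,\ell]$. Since $\mu'=-2\int\zeta\zeta'\partial_1f\,dh$ and $|\partial_1f|^2\le2g|\nabla f|$, the Cauchy–Schwarz inequality gives
$$\max\mu\le\nu(s)+3\,\Gamma^{1/2}(\ell\max\mu_++\Gamma)^{1/2}.$$
Hence $\max\mu\le2\nu(s)+C\ell\Gamma$, and the claim follows. ∎

We often use (b) in the following form. If $z-z'\perp n$ and $|z-z'|\le\ell D$, then
$$\int_{B(z,D)}|\nabla f|\lesssim\int_{B(z',3D)}|\nabla f|+\ell\int g, \tag{3}$$
where the last integral is over the $3D$-neighborhood of the segment $[z,z']$.

The norm $\|\cdot\|_*$ gives finer information. Given a bounded slope $p$, we use the coordinates $s=z_1$, $h=z_2-pz_1$ and the components $v^s=v_1$, $v^h=v_2-pv_1$. For a divergence-free $v$ and a sign $\varsigma=\pm1$, put
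$$a=\partial_sv^s=-\partial_hv^h,\quad b=\partial_hv^s,\quad c=\partial_sv^h,\qquad q=|c|+\frac{a^2}{|\nabla v|}+(\varsigma b)_- .$$
The quantity $q$ vanishes for monotone shears along the lines $\{h=\text{const}\}$. It is elementary that
$$|a|\le(q|\nabla v|)^{1/2},\qquad|\nabla v|\lesssim|b|+q,\qquad(a^2+b^2)^{1/2}-\varsigma b\lesssim q. \tag{4}$$
So Lemma 1(b) holds in these coordinates with $|\nabla v|$ and $q$ in place of $|\nabla f|$ and $g$.

**Lemma 2.** *Let $v$ be smooth and divergence-free on $\mathcal R=\{|s|\le\ell,\ |h|\le h_0\}$. Let $S\subset[-\ell,\ell]$ meet each of the intervals $\pm[\ell/2,\ell]$ in measure at least $c_0\ell$. Then, for a suitable sign $\varsigma$,*
$$\int_{\mathcal R\cap\{|s|\le\ell/2\}}q\lesssim J(\nabla v;\mathcal R)+\frac1\ell\int_S|v(s,-h_0)|\,ds+\frac1{\ell^2}\int_{\mathcal R}|\nabla v|,$$
*with a constant depending only on $h_0$, $c_0$ and the bound on $p$.*

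*Proof.* Let $A$ be trace-free, with entries $\hat a,\hat b,\hat c$ in the positively oriented orthonormal frame whose first vector points along $(1,p)$. Then
$$\|A\|_*=\max\Big\{|\hat b-\hat c|,\ \big(4\hat a^2+(\hat b+\hat c)^2\big)^{1/2}\Big\}.$$
The change of frame is triangular. Thus $c=(1+p^2)\hat c$, $a=\hat a+O(|\hat c|)$ and $b=(1+p^2)^{-1}\hat b+O(|\hat a|+|\hat c|)$. It follows that
$$\|A\|_*-|\hat b|\sim|c|+a^2/|A|,\qquad q\lesssim q':=\|A\|_*-\varsigma\hat b. \tag{5}$$
For the second bound, note that $(1+p^2)\varsigma b\ge\|A\|_*-C(q'\|A\|_*)^{1/2}-Cq'\ge-Cq'$.

Choose $\chi(s)\in[0,1]$ with $\chi=1$ on $[-\ell/2,\ell/2]$, $\chi(\pm\ell)=0$ and $|\chi'|\lesssim\ell^{-1}1_S$. Integrating over $\mathcal R$, set
$$\bar A=\int\chi^2\nabla v,\quad X=\int\chi^2|\nabla v|,\quad\sigma=\int|\nabla v|,\quad Q=\int\chi^2q,$$
where $\varsigma$ is the sign of the entry $\hat b$ of $\bar A$. Write $J$ and $\beta$ for the first two terms on the right of the claim.

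If $|\bar A|$ is less than a small multiple of $X$, then $Q\lesssim X\lesssim J$. Otherwise, (5) gives $Q\lesssim J+|\bar c|+\bar a^2/|\bar A|$ with $|\bar A|\gtrsim X$. Integrate by parts in $s$, and compare $v(s,h)$ with $v(s,-h_0)$. This yields
$$|\bar a|\lesssim\beta+\frac1\ell\int\chi|b|\lesssim\beta+\frac{(X\sigma)^{1/2}}{\ell},\qquad|\bar c|\lesssim\beta+\frac1\ell\int\chi|a|\lesssim\beta+\frac{(Q\sigma)^{1/2}}\ell .$$
Since also $|\bar a|\lesssim|\bar A|$, we obtain $Q\lesssim J+\beta+\sigma/\ell^2+(Q\sigma)^{1/2}/\ell$. Young's inequality finishes the proof. ∎

Finally, gaps are summable over scales.

**Lemma 3.** *Let $M$ be large, and let $A$ be a matrix field on $(0,T)\times\mathbb R^2$ with $\iint|A|\le M$ and $\int J(A;\mathbb R^2)\,dt\le\eta$. Put $A_k=A*\varphi_{M^{-k-20}}$. There are functions $E_k\ge0$ with $\sum_{|k|\le M}\iint E_k\lesssim\eta+M^{-5}$ such that, at almost every time,*
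$$J(A_k;B)\le\int_BE_k\qquad\text{whenever }\operatorname{diam}B\le M^{3-k}.$$

*Proof.* Write $\Psi(A)=\max_{\Phi\in K}\Phi:A$ with $K$ compact and convex. Let $S_j$ be the maximum of $\iint\Phi:A$ over measurable $K$-valued fields that are $M^j$-Lipschitz in space. The $S_j$ increase with $j$ and lie in an interval of length $\eta$. Moving the mollifier onto the test field shows that $\iint\Psi(A_k)\le S_{k+21}$. If $\Phi$ attains $S_{k-10}$, then $\iint\Phi:A_k\ge S_{k-10}-M^{-29}$. Set
$$E_k=\Psi(A_k)-\Phi:A_k+M^{-7}|A_k|.$$
The sum of the integrals telescopes. The bound on $J(A_k;B)$ follows by freezing $\Phi$ at a point of $B$. ∎

## 3 Proofs

Until the proofs of the theorems, all vector fields are divergence-free and belong to $L^1((0,T);C^k)$ for every $k$. A *path measure* is a finite measure $\pi$ on absolutely continuous curves $\gamma$ such that the law of $\gamma(t)$ has density at most $2$ for each $t$. The *mass* of a set of curves is its outer $\pi$-measure. We fix $0<\kappa<1/100$, take $M$ large depending on $\kappa$, and put
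$$\eta=M^{-1/2-\kappa},\qquad L=\lceil M^{1/3+\kappa}\rceil .$$

The main estimate is local. It says that if the strain is paid for by nearby curves, then an empty ball stays almost empty.

**Proposition 1.** *Let $v$ be defined on a flat torus containing $B_{50}$, with $\bar v_{B_1}=0$ at all times. Let $\pi$ be a path measure on curves that start outside $B_{50}$. Assume the following.*

- **(H1)** $\iint_{B_{50}}|\nabla v|\le M$ *and* $\int J(\nabla v;B_{50})\,dt\le\eta$.
- **(H2)** $\iint1_{B_{50}}(\gamma)\,|\dot\gamma-v(\gamma)|\,dt\,d\pi\le M^{2-4L}$.
- **(H3)** *There is $g\ge0$ with $\iint g\le\eta$ such that, for every Borel set $U\subset(0,T)\times B_{50}$,*
$$\iint_U|\nabla v|\le\iint_Ug+M\,\pi\big\{\gamma:\ |\gamma(t)-z|<2M^{-4L}\text{ for some }(t,z)\in U\big\}.$$

*Then the curves that enter $B_1$ have mass at most $1/M$.*

We assume (H1)–(H3) until the proposition is proved. Let $n_i(t)$ be the directions in (2) for $B_{50}$, and let $E_k$ be given by Lemma 3 for $1_{B_{50}}\nabla v$. After enlarging $g$, we have
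$$g\ge\sum_i\big(|\nabla v_i|-n_i\cdot\nabla v_i\big)+\sum_kE_k\ \text{ on }B_{50},\qquad\iint g\lesssim\eta. \tag{6}$$

We first show that few curves can enter a ball in which the strain is small.

**Lemma 4.** *There is an absolute $\delta_0>0$ with the following property. Let $B_t=B(z(t),D)\subset B_{49}$ for $0\le t\le t'$, where $M^{-k-1}\le D\le M^{-k}$ and $k\le L$. Suppose that*
$$\int_0^{t'}\Big(D^{-2}\int_{B_t}|\nabla v|+D^{-1}|\dot z-\bar v_{B_t}|\Big)dt\le\delta_0 .$$
*Then, for any path measure satisfying (H2), the curves that visit both $\frac12B_t$ and the complement of $B_t$ have mass*
$$\lesssim D^{-2}\Big(\iint_{B_t}E_k\Big)^2+M^{-10}D^2. \tag{7}$$
*Moreover,*
$$\iint_{\frac13B_t}|\nabla v|\lesssim\iint_{B_t}\big(g+M^{1/2}E_k\big)+M^{-9}D^2. \tag{8}$$

*Proof.* Let $\tilde v=v*\varphi_{M^{-k-20}}$. Apply (2) and Lemma 1(a) to the components of $\tilde v$ on $\frac9{10}B_t$. On $\frac23B_t$ we get $|\tilde v-\dot z|\le\sigma(t)+F$, where $\int\sigma\,dt\le D/20$ and $\|F(t)\|_{L^2}\lesssim\int_{B_t}E_k$.

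Each curve in question travels a distance $D/6$ relative to $z$ inside $\frac23B_t$. Along this part of the curve, either $\int F(\gamma)\,dt$ or $\int|\dot\gamma-\tilde v(\gamma)|\,dt$ exceeds $D/20$. By Minkowski's inequality, the first integral has $L^2(\pi)$ norm $\lesssim\iint_{B_t}E_k$. The second has $L^1(\pi)$ norm $\lesssim M^{2-4L}+M^{-19}D^3$. Chebyshev's inequality gives (7).

For (8), insert (7) into (H3). The strain in $B_t$ is also at most $D^2$, and $\min\{MX^2D^{-2},D^2\}\le M^{1/2}X$. ∎

There is an absolute $\delta_1>0$ such that Lemma 4 applies to the fixed ball $B_3$ as long as its strain is at most $\delta_1$. If this holds up to time $T$, then (7) proves the proposition. Otherwise we decrease $T$ so that
$$\iint_{B_3}|\nabla v|=\delta_1,\qquad\text{and hence}\qquad\iint_{B_1}|\nabla v|\lesssim M^{-\kappa}. \tag{9}$$
We will show that (9) is impossible.

To follow the strain on its way into $B_3$ we use markers. Let $\alpha=10^{-6}$ and $D_0=M^{-L}$, and let $\delta>0$ be a sufficiently small absolute constant. Define the downward cones
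$$\mathcal C_j(y)=\{z:\ |z_1-y_1|<j\alpha(y_2-z_2)\},\qquad\mathcal C(y)=\mathcal C_4(y)\cup B(y,D_0).$$
A *marker* is a point $x\in D_0\mathbb Z^2\cap B((0,10),\alpha^2)$. It moves according to $\dot Y_x=\bar v_{B(Y_x,D_0)}$, $Y_x(0)=x$. Let $T_x$ be the first time $t$ at which
$$\int_0^t\int_{\mathcal C(Y_x)\cap B(Y_x,D)}|\nabla v|=\delta D^2\qquad\text{for some }D\in[D_0,21/2], \tag{10}$$
and let $T_x=T$ if there is none. The marker is *alive* for $t\le T_x$.

Poincaré's inequality on dyadic sectors shows that every moving ball $B_t\subset\mathcal C(Y_x)\cap B(Y_x,D)$ of radius at least $\alpha^2D$ satisfies
$$\int_0^{T_x}|\dot Y_x-\bar v_{B_t}|\,dt\le C\delta D. \tag{11}$$
In particular, Lemma 4 applies to such a ball if it is translated along with $Y_x$. By a continuity argument, living markers satisfy
$$|Y_x-x|\le C\delta,\qquad|Y_x-Y_{x'}-(x-x')|\le C\delta|x-x'|. \tag{12}$$
For the first bound, use (11) with the ball $B_\alpha$, together with (9) and $\bar v_{B_1}=0$. For the second, use the ball of radius $d=|x-x'|$ centered at $Y_x-2\alpha^{-1}d\,e_2$, which lies in both cones.

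For $f\ge0$ we set
$$f^*(x)=\sup_{D_0\le D\le25}\frac1{D^2}\int_0^{T_x}\!\!\int_{B(Y_x,D)}f,\qquad G_x(D,t)=\frac1{D^2}\int_0^t\!\int_{B(Y_x,D)}|\nabla v|.$$
By (12), initially well separated balls around markers stay disjoint while the markers are alive. The Vitali covering lemma therefore gives
$$\text{the proportion of markers with }f^*\ge\lambda\text{ is }\lesssim\lambda^{-1}\iint f. \tag{13}$$

A grid of mesh $D/100$ divides the markers into $\lesssim D^{-2}$ *cells at scale $D$*. In each cell we choose a *representative* with the largest $T_x$. A living marker is within $D/10$ of its representative, which is also alive. The balls $B(Y_x,CD)$ around living representatives have bounded overlap.

The next lemma says that most markers die at the smallest scale, and that they see little strain while they lie well inside the cone of another marker.

**Lemma 5.** *After a rotation of the coordinates by a multiple of $\pi/2$, at least half of the markers have the following properties.*

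*(a) $g^*(x)\le M^{-1/2-\kappa/2}$ and $|\nabla v|^*(x)\le CM$.*

*(b) $G_x(D,T_x)\ge\delta$ for some $D\in[D_0,2D_0]$.*

*(c) Suppose that $x$ and $x'$ are alive at time $t$, that $Y_x(t)\in\mathcal C_2(Y_{x'}(t))$, and that $G_x(D,t)>M^{-\kappa/2}$ for some $D\in[D_0,1]$. Then $|Y_x(t)-Y_{x'}(t)|\lesssim D$.*

*Proof.* The rotations give four families of markers. Suppose that each contains a marker with $T_x=T$. Every line through $B_3$ meets the axis of one of these four cones, at a distance between $5$ and $10.3$ from its apex. Cover $B_3$ by balls of radius $\alpha$ and apply (3) to each $v_i$, along the lines perpendicular to $n_i(t)$. This gives $\delta_1\lesssim\delta+\eta$, which is false for small $\delta$. We may thus assume that $T_x<T$ for all markers.

Next, let $\mathcal I_t$ be the union over living markers of $\mathcal C_3(Y_x)\cap\{D_0\le|z-Y_x|\le1\}$. We claim that
$$\iint_{\mathcal I_t}|\nabla v|\lesssim M^{-\kappa}\log M. \tag{14}$$
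For dyadic $D\in[D_0,1]$, consider a cell at scale $\alpha^2D$. The parts of its living cones at distance between $D/2$ and $D$ from their apexes are covered by $O(1)$ balls $\frac13B_t$. Here each $B_t$ has radius $\alpha D/10$, lies in the cone $\mathcal C_4$ of the representative, and moves with it. Sum (8) over the cells and over $D$. The result is $\lesssim(M^{1/2}\eta+L\eta+LM^{-9})\log M$, which proves (14).

Call $n_i(t)$ *steep* if $|n_i\cdot e_2|<\alpha^{1/2}$. In that case, every line perpendicular to $n_i$ through the rectangle $[-50\alpha,50\alpha]\times[-1,11]$ meets $B_{1/2}$. Let $g_1$ be the sum of $|\nabla v_i|$ over the steep $n_i$, restricted to this rectangle. By (3), (6) and (9), $\iint g_1\lesssim M^{-\kappa}$. Put
$$f=g_1+|\nabla v|\,1_{\mathcal I_t\cup B_1}.$$
By (13), at least half of the markers satisfy (a) and $f^*(x)\le M^{-\kappa/2}$. Let $x$ be one of them.

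Let $D$ be a radius at which (10) holds at time $T_x$, and suppose that $D>2D_0$. Then the strain in $\mathcal C_4(Y_x)\cap\{D/2\le|z-Y_x|\le D\}$ is at least $\frac34\delta D^2$. Cover this set by balls of radius $\alpha D/100$. The steep components contribute $\lesssim f^*(x)D^2$. For the others, the line through the center of a ball perpendicular to $n_i$ meets the axis of the cone within distance $D/100$.

By (3), it remains to bound the strain in $O(1)$ balls $\frac13B_t$, where $B_t$ is centered on the axis and has radius $\alpha D/2$. Each $B_t$ lies either in $B_1$ or in $\mathcal C_4(Y_x)\cap B(Y_x,21/2)$. We use $f^*$ in the first case, and (8) with (a) in the second. Altogether $\delta D^2\lesssim M^{-\kappa/2}D^2$, a contradiction. This proves (b).

In (c), suppose that the distance is a large multiple of $D$. By (12), $B(Y_x,D)\subset\mathcal I_{t'}$ at all earlier times $t'$. Hence $G_x(D,t)\le f^*(x)\le M^{-\kappa/2}$. ∎

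We now select a scale. Let $\tau$ be a sufficiently small multiple of $\kappa$. From here on, implicit constants may depend on $\kappa$, and $X\lessapprox Y$ means $X\lesssim M^{C\tau}Y$ with an absolute $C$.

Put $j_0=\lceil3/\tau\rceil$ and $D_j=D_0M^{j\lfloor L/(2j_0)\rfloor}$. For the markers of Lemma 5, the numbers
$$\lambda_j(x)=\sup_{D_0\le D\le D_j}G_x(D,T_x),\qquad1\le j\le j_0,$$
increase with $j$ and lie in $[\delta,CM]$. By the pigeonhole principle, there are $j<j_0$ and $\lambda\in[\delta,CM]$ such that a proportion $\gtrsim1$ of these markers satisfy
$$\lambda\le\lambda_j(x)\le\lambda_{j+1}(x)\le M^{2\tau}\lambda. \tag{15}$$
We discard all other markers, and form cells and representatives from the remaining ones.

Let $P_t$ be the set of positions of the living markers. The union of the cones $\mathcal C_2(y)$ with $y\in P_t$ is the subgraph $\{z_2<H(t,z_1)\}$ of a $(2\alpha)^{-1}$-Lipschitz function. This graph is the front. We put
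$$d(t,z)=\max\{\operatorname{dist}(z,P_t),\ H(t,z_1)-z_2\}.$$
This function is Lipschitz in $z$, and $|H-z_2|\lesssim d$. By Lemma 5(c),
$$d(t,Y_x(t))\lesssim D\qquad\text{if }t\le T_x\text{ and }G_x(D,t)>M^{-\kappa/2}. \tag{16}$$

By (15), applied to the representatives at scale $D_{j+1}$, the strain in $\{d\le D_{j+1}/2\}$ is $\lessapprox\lambda$. There are $\gtrsim L$ scales $D_*=M^{-k}$ between $M^{30}D_j$ and $M^{-30}D_{j+1}$. Hence for one of them, with $\mathcal A=\{M^{-11}\le d/D_*\le M^3\}$,
$$\iint E_k\lesssim\frac\eta L,\qquad\iint_{\mathcal A}|\nabla v|\lessapprox\frac\lambda L,\qquad\iint_{\mathcal A\cap\mathcal I_t}|\nabla v|\lesssim\frac1L. \tag{17}$$

Next we select a point. By (13) and (15), the strain within distance $D_j$ of $P_t$ is $\gtrsim\lambda$. Together with the upper bound in (15), this shows that $\gtrapprox D_*^{-2}$ representatives at scale $D_*$ have $G_x(D_*,T_x)\gtrsim\lambda$. For each of them, let $I_x$ be the final part of $[0,T_x]$ that carries half of this integral. By (16), the representatives with $t\in I_x$ lie within $CD_*$ of a Lipschitz graph. Therefore
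$$\sum_x\frac{1_{I_x}(t)\,1_{\{|z-Y_x|\le M^2D_*\}}}{1+|z-Y_x|/D_*}\lesssim\log M\qquad\text{for all }(t,z).$$
We integrate this against $g$, against $|\nabla v|1_{\{d\le D_{j+1}/2\}}$, and against the three integrands in (17). We then fix a representative $x$ for which all five contributions are at most ten times their averages.

Dilate space so that $D_*=1$. Write $Y=Y_x$ and $I_x=[t_1,T_x]$, and put
$$\tilde v=v*\varphi_{M^{-20}},\qquad W=\{d\le M^{-10}\},\qquad\omega=\frac{1_{B(Y,M^2/2)}}{1+|z-Y|}.$$
With time integrals over $I_x$, we have obtained
$$\begin{gathered}\iint\omega|\nabla v|\lessapprox\lambda,\qquad\iint\omega g\lessapprox\eta,\qquad\iint\omega E_k\lessapprox\frac\eta L,\\ \iint_{W^c}\omega|\nabla\tilde v|\lessapprox\frac\lambda L,\qquad\iint_{\{z_2<H-M^{-10}\}}\omega|\nabla v|\lessapprox\frac1L.\end{gathered} \tag{18}$$
Since $2|\nabla\tilde v|\ge\sum_in_i\cdot\nabla\tilde v_i\ge(|\nabla v|-g)*\varphi_{M^{-20}}$, we also have
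$$\iint_{B(Y,2)}|\nabla\tilde v|\gtrsim\lambda. \tag{19}$$
So nearly all of the strain lies in the thin layer $W$.

We pass to the frame that starts at $Y(t_1)$ and moves with the mean of $v$ over $B(Y-e_2,\alpha)$. By (11), $|Y|\le1$ on $I_x$. Set
$$\ell=\lambda^{1/2}M^{5/12+\kappa/2},\qquad R=\ell/\alpha^2,\qquad e=M^{-\kappa}\big(M^{-5/6}+\lambda^{-1/2}M^{-3/4}\big).$$
Then
$$\int_{I_x}\!\int_{-R}^R\ \sup_{|z_2|\le R,\ z_2<H-M^{-10}}|v|\ dz_1dt\lessapprox\frac\ell L,\qquad\int_{I_x}\!\int_{-R}^R\ \sup_{|z_2|\le R}|v|\ dz_1dt\lessapprox\lambda\ell. \tag{20}$$
To see this, integrate $\nabla v$ vertically down to a square of side $2R$ that lies in $\mathcal C_1(Y)$ at distance $CR$ from $Y$, and use Poincaré's inequality in that square. A chain of sectors bounds the mean of $v$ on the square by $C\int_{\{z_2<H-M^{-10}\}}\omega|\nabla v|$. Now (20) follows from (18).

We show that the front is flat over the length $\ell$, and that near it the field is close to a shear in a fixed direction. From now on, $a,b,c$ and $q$ refer to $\tilde v$.

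**Lemma 6.** *There are an interval $I=[t_1,t_2]\subset I_x$, a slope $|p|\le1/\alpha$, signs $\varsigma(t)$ and a large absolute constant $h_0$ such that $\mathcal B=\{|s|\le\ell/2,\ |h|\le h_0\}$ has the following properties.*

*(a) All but $\lessapprox\ell/L$ representatives at scale $1$ travel a distance at most $1$ during the part of $I$ in which they are alive and in $4\mathcal B$.*

*(b) $\int_I\int_{\mathcal B}q\lessapprox e\ell$ and $\int_I\int_{\frac12\mathcal B}|\nabla\tilde v|\gtrsim\lambda\ell$.*

*(c) The curves with $\gamma(t_1)\in\mathcal B$ and $\operatorname{dist}(\gamma(t_1),P_{t_1})\le M^{-3}$ have mass $\lesssim M^{-1-\kappa}\ell$.*

*Proof.* Call $t\in I_x$ *active* if
$$\sigma(t):=\int_{B(Y,2)}|\nabla\tilde v|>M^{\kappa/2}\Big(\ell\int_{B_R}E_k+\frac1\ell\int_{B_R\setminus W}|\nabla\tilde v|\Big).$$
By (18), the bracket has time integral $\lessapprox\ell^2\eta/L+\lambda/L\lesssim M^{-\kappa}\lambda$. By (19), the active times carry $\gtrsim\lambda$ of $\int\sigma\,dt$.

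At an active time, apply (2) on $B_R$, and then Lemma 1(b) to a component of $\tilde v$ that carries half of $\sigma(t)$. We find a line $\mathcal L_t$ through $Y(t)$ such that $|\nabla\tilde v|$ has integral $\gtrsim\sigma(t)$ over every perpendicular segment of length $8$ centered on $\mathcal L_t\cap B_{R/2}$. The centers of the segments that miss $W$ thus form a set of length $\lesssim M^{-\kappa/2}\ell$. At all other centers, $d\lesssim1$. Since $H$ is Lipschitz, the slope of $\mathcal L_t$ is at most $1/\alpha$.

Choose an active time $t_2$ such that the earlier active times still carry $\gtrsim\lambda$, and let $p$ be the slope of $\mathcal L_{t_2}$.

By (11), a marker at $Y'$ travels at most $C\delta+C\iint_{B(Y'-e_2,\alpha)}|v|$ during any set of times in its life. For the living representatives at scale $1$, these balls have bounded overlap and lie in $\{z_2<H-1/3\}$. So (a) follows from (20), for any fixed $h_0$.

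At time $t_2$, each of the intervals $\pm[0.6\ell,0.9\ell]$ contains the abscissae of $\gtrsim\ell$ well separated living representatives with $|h|\le C$. By (a), most of them stay within distance $1$ of these positions throughout $I$. Hence for every $t\in I$ we have $H(t,s)\ge ps-C$ on a set $S_t$ that is admissible in Lemma 2. For large $h_0$, that lemma together with (18) and (20) gives
$$\int_I\int_{\mathcal B}q\lessapprox\frac{\ell\eta}L+\frac1L+\frac\lambda\ell\lesssim e\ell .$$

If $t\in I$ is active, then $\mathcal L_t$ comes within distance $C$ of the graph of $H$ over points of $S_t$ on both sides of the origin. It also passes within distance $1$ of the origin. Therefore $|h|\le C$ on $\mathcal L_t\cap\{|s|\le\ell\}$. For large $h_0$ this gives $\int_{\frac12\mathcal B}|\nabla\tilde v|\gtrsim\ell\sigma(t)$, which completes (b).

For (c), consider the $\lesssim\ell M^4$ representatives $x'$ at scale $M^{-2}$ that are alive and near $\mathcal B$ at time $t_1$. If $G_{x'}(M^{-2},t_1)\le M^{-\kappa/2}$, then Lemma 4 applies to $B(Y_{x'},M^{-2})$ on $[0,t_1]$. By Lemma 5(a), the concentric ball of half the radius contains mass $\lesssim M^{-1-\kappa}M^{-4}$. By (16), the other representatives lie within $CM^{-2}$ of the front, and this layer has area $\lesssim\ell M^{-2}$. ∎

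By (H3) and Lemma 6(b), curves of mass $\gtrsim\lambda\ell/M$ must reach the front. We now show that they cannot.

*Proof of Proposition 1.* Put $D=M^{-4}$. For an aspect ratio $1\le\Lambda\le M^{9/10}$, we use the stretched coordinates $y=(s/(\Lambda D),\,h/D)$. Let $Q_n(y)$ be the square of half-side $n$ around $y$ in these coordinates. Its diameter before stretching is much smaller than $M^{-3}$. The field $\tilde v$ becomes a divergence-free field $w$ with
$$\nabla w=\begin{pmatrix}a&b/\Lambda\\\Lambda c&-a\end{pmatrix},\qquad|\nabla w|\lesssim\Lambda q+\frac{|\nabla\tilde v|}\Lambda. \tag{21}$$
Integrals over the squares $Q_n$, and masses in them, are taken in the stretched coordinates. By (H2), replacing $\dot\gamma$ by $v(\gamma)$ produces errors below any fixed power of $1/M$, and we omit them.

**Case 1: $\lambda\le M^{5/6}$.** We take $\Lambda=M^{\kappa/4}\lambda$ and note that $\lambda e\lesssim M^{-\kappa}$.

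We first choose a marker. By Lemma 6(b) and (18), the integral of $|\nabla\tilde v|$ over $W\cap\frac12\mathcal B$ is $\gtrsim\lambda\ell$. The layer $W$ is covered by the balls $B(Y_{x'},\alpha^2D)$ around living representatives at scale $\alpha^2D$. By (15), those whose cell at scale $1$ is exceptional in Lemma 6(a) contribute $\lessapprox\lambda\ell/L$.

Any other representative whose ball meets $\frac12\mathcal B$ moves by at most $2$ during $I'=I\cap[0,T_{x'}]$. There are thus $\lesssim\ell D^{-2}$ of them, and by (15) each contributes $\lessapprox\lambda D^2$. Hence $\gtrapprox\ell D^{-2}$ of them contribute $\gtrsim\lambda D^2$ each. Their squares $Q_7$ lie in $\mathcal B$ and overlap $\lesssim\Lambda$ times. By averaging, one of them satisfies, with $Q_n=Q_n(Y_{x'})$ and time integrals over $I'$,
$$\iint_{Q_7}q\lessapprox e,\quad\iint_{Q_7}|\nabla v|\lessapprox\lambda,\quad\iint_{Q_7\setminus W}|\nabla\tilde v|\lessapprox\frac\lambda L,\quad\iint_{Q_7}g\lessapprox\eta. \tag{22}$$
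By Lemma 6(c), we may also require that the mass in $Q_7$ at time $t_1$ is $\lessapprox M^{-1-\kappa}$. Since $\Lambda^2e\lesssim M^{-\kappa/2}\lambda$, Lemma 1(b) and (4) spread the strain near the marker along the square:
$$\iint_{Q_2}|\nabla\tilde v|\gtrsim\lambda. \tag{23}$$

We now bound the mass that crosses from outside $Q_5$ into $Q_3$. Subtract from $w$ its mean over $Q_6$, and put $N(t)=\int_{Q_6}|\nabla w|$. By (21) and (22), $\int N\,dt\lessapprox M^{-\kappa/4}$. The mean of $|w|$ on any horizontal or vertical line of $Q_6$ is $\lesssim N$. Hence, by (11), the marker moves by at most $1/2$ relative to the mean flow. Moreover, $|w|\lesssim N$ everywhere on some horizontal line of $Q_6$ above $Q_5$, and on one below it.

Let $F_i=(|w_i|-CN)_+$, and let $W'=\{|z_2-H|\le CM^{-10}\}\supset W$. On $Q_5\setminus W'$ we have
$$F_1\le\min\Big\{\int|a|\,dy_1,\ \frac1\Lambda\int q\,dy_2\Big\},\qquad F_2\le\min\Big\{\Lambda\int q\,dy_1,\ \int1_{W^c}|a|\,dy_2\Big\}.$$
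The second bound on $F_1$ holds because $\partial_2(\varsigma w_1)\ge-q/\Lambda$. The second bound on $F_2$ holds because we can integrate vertically away from the front, without meeting $W$.

Multiply the two bounds for each $F_i$ and integrate. With (4), (22) and the Cauchy–Schwarz inequality, we obtain
$$\Big(\int_{I'}\|F_1+F_2\|_{L^2(Q_5\setminus W')}\,dt\Big)^2\lessapprox\mu:=e^{3/2}\lambda^{1/2}\big(\Lambda^{-1}+\Lambda L^{-1/2}\big).$$
The layer $W'\cap Q_5$ has area $\lesssim M^{-6}$, so Sobolev's inequality gives $\iint_{W'\cap Q_5}|w|\lesssim M^{-3}$. In stretched coordinates, $v-\tilde v$ has integral at most $M^{-14}$. As in Lemma 4, the crossing curves thus have mass $\lessapprox\mu+M^{-3}$.

Apply (H3) to a small neighborhood of $Q_2$. With (23), it yields $\lambda\lessapprox M^{-\kappa}+M\mu$. But $e\lesssim M^{-3/4}$ and $e^{3/2}\lambda^{1/2}\lesssim M^{-5/6-3\kappa/2}$, so
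$$\frac{M\mu}\lambda\lesssim Me^{3/2}+M^{1+\kappa/4}e^{3/2}\lambda^{1/2}L^{-1/2}\lesssim M^{-1/8}+M^{-\kappa}.$$
Since $\lambda\ge\delta$, this is a contradiction.

**Case 2: $\lambda>M^{5/6}$.** Now $e\sim M^{-5/6-\kappa}$, and we take $\Lambda=(\lambda/(Le))^{1/2}\lesssim M^{3/4}$.

Let $\Omega_t$ be the set of points whose backward trajectory under $v$ was within distance $8D$ of $P_{t'}$ at all times $t'\le t$. This set is transported by $v$, except that it loses points. Let $\mathcal X_t$ be the set of $z\notin\Omega_t$ for which the segment $z+[0,7D]e_2$ meets $W$. We claim that
$$|\mathcal X_t\cap Q_5(y)|\lesssim1/M\qquad\text{for all }y. \tag{24}$$
Suppose that $z+\varrho e_2\in W$ with $0\le\varrho\le7D$. If $\varrho\le CM^{-10}$, then $z$ lies in a layer of stretched area $\lesssim M^{-6}$. Otherwise $B(z,\alpha\varrho)$ lies in the cone $\mathcal C_4$ of a living marker, within distance $8D$ of it. Translate this ball backward along with the marker, and apply (7) to the trajectories of $v$. By Lemma 5(a), all but a fraction $\lesssim1/M$ of $B(z,\alpha\varrho/2)$ belongs to $\Omega_t$. The Vitali covering lemma gives (24).

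Fix a smooth probability density $\chi$ supported in $[-1,1]\times[-4,-3]$. In stretched coordinates, define
$$m(t,y)=\int1_{\Omega_t}(y+\xi)\chi(\xi)\,d\xi,\qquad\Gamma(t,y)=\int1_{\Omega_t^c}(y+\xi)\,|\hat v(y+\xi)-\hat v(y)|\,|\nabla\chi(\xi)|\,d\xi,$$
where $\hat v$ is the field $v$ in these coordinates. By incompressibility, the fluxes of $\Omega_t$ and of its complement against $\nabla\chi$ sum to zero. Hence $m(t,\gamma(t))$ increases at a rate of at most $\Gamma(t,\gamma(t))$.

We estimate $\Gamma$ almost entirely by the strain outside $W$. Put
$$f=\Lambda q+\Lambda^{-1}\big(1_{W^c}|\nabla\tilde v|+M^{-1/2}|\nabla v|\big).$$
We claim that if $m(t,y_0)\le1/2$, then
$$\int_{Q_1(y_0)}\big(\Lambda^{-1}|\nabla\tilde v|+\Gamma\big)\lesssim\int_{Q_6(y_0)}f. \tag{25}$$
Take $y_0=0$. By (24), the segment $\{y_1\}\times[-2,2]$ misses $W$ for a set of $y_1\in[-1,1]$ of measure $\gtrsim1$. Apply Lemma 1(b) with these segments. It shows that $\Lambda^{-1}|\nabla\tilde v|$, and hence $|\nabla w|$, has integral $\lesssim\int_{Q_6}f$ over $S=[-2,2]\times[-1,1]$. By Poincaré's inequality, so does $|w-\bar w_S|$.

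Every point of $[-2,2]\times[-5,-2]$ outside $\Omega_t\cup\mathcal X_t$ is joined to $S$ by a vertical segment that misses $W$. So the same bound holds for the integral of $|w-\bar w_S|$ over these points. On $\mathcal X_t$, (24) and Sobolev's inequality bound this integral by $CM^{-1/2}\int_{Q_5}|\nabla w|$. Finally, $\int_{Q_5}|\hat v-w|\lesssim M^{-16}\int_{Q_6}|\nabla v|$. This proves (25).

Return to unstretched coordinates and sum (25) over a covering. By (18), Lemma 6(b) and $L\le M^{1/2}$,
$$\int_I\int_{\frac34\mathcal B\cap\{m\le1/2\}}\big(\Lambda^{-1}|\nabla\tilde v|+\Gamma\big)\lessapprox\ell\,(\lambda e/L)^{1/2}. \tag{26}$$
In particular, the integral of $|\nabla\tilde v|$ over this set is $\lessapprox\lambda\ell/L$. Its integral over $\frac12\mathcal B\cap\{m>1/2\}$ is therefore $\gtrsim\lambda\ell$.

Let $\psi$ be a cutoff supported in $\frac34\mathcal B$, equal to $1$ on $\frac23\mathcal B$, with $|\nabla\psi|\lesssim1$. Put $\Theta=\psi\min\{m,1/2\}$. The set $\{m>0\}$ lies within $M^{-3}$ of $P_t$, and hence in $\{z_2\le H+CM^{-3}\}$. We bound the initial value of $\Theta$ by Lemma 6(c), the growth of $m$ by (26), and the change of $\psi$ by (20). This gives
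$$\int\sup_{t\in I}\Theta(t,\gamma(t))\,d\pi\lessapprox\ell\big(M^{-1-\kappa}+(\lambda e/L)^{1/2}+L^{-1}+M^{-3}\lambda\big).$$
Since $m$ is $CM^4$-Lipschitz, every curve that comes within $2M^{-20}$ of $\frac12\mathcal B\cap\{m>1/2\}$ has $\sup\Theta\ge1/4$. So (H3) implies
$$\lambda\lessapprox M(\lambda e/L)^{1/2}+M/L\lesssim\lambda^{1/2}M^{5/12-\kappa}+M^{2/3}.$$
This contradicts $\lambda>M^{5/6}$. Thus (9) is impossible in both cases. ∎

It remains to find a range of scales in which (H1)–(H3) hold.

**Lemma 7.** *Let $0<\theta<6/11$. Let $u$ be a vector field on $\mathbb T^2$ with flow $\phi$, and put $M_0=1+\|\nabla u\|_1$. Let $\pi$ be a path measure with densities at most $1$, on curves that start in a horizontal or vertical strip $\Sigma$ of width $1/2$. If $\iint|\dot\gamma-u(\gamma)|\,dt\,d\pi\le r\le1/2$, then*
$$\pi\{\gamma(T)\notin\phi_T(\Sigma)\}\le C_\theta M_0|\log r|^{-\theta}.$$

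*Proof.* Choose $\kappa$ with $\theta(11/6+3\kappa)\le1$, and define $M$ by $M^{11/6+3\kappa}=|\log r|$. We may assume that $M$ is large. Put $n=\lceil M/\eta\rceil$ and $r_i=M^{-i(4L+2)}$. Since $|\log r_n|\lesssim M^{11/6+2\kappa}\log M$, we have $r\le r_n^4$. Add to $\pi$ the trajectories of $u$ that start in $\Sigma$, weighted by Lebesgue measure.

We first charge the strain to the curves. Let $\xi_t(\gamma)\in(0,1]$ denote the unused fraction of the budget of $\gamma$. With $\nu=r_n^3$, put
$$\mu_i(t,z)=\int1_{\{|\gamma(t)-z|<r_i\}}\xi_t\,d\pi,\qquad S_i=\prod_{j=i}^n\frac\nu{\nu+\mu_j},\qquad S_{n+1}=1 .$$
We define $\xi$ by $\xi_0=1$ and
$$M\partial_t\xi_t(\gamma)=-\frac{\xi_t(\gamma)}\nu\sum_{i=1}^n\int_{B(\gamma(t),r_i)}S_i|\nabla u|\,dz. \tag{27}$$
The right-hand side is Lipschitz in $\xi$ in the supremum norm, with a constant that is integrable in time. So Picard iteration gives a solution. Since $S_{i+1}-S_i=S_i\mu_i/\nu$, equation (27) charges the part $(S_{i+1}-S_i)|\nabla u|$ of the strain to curves within distance $r_i$. In particular,
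$$\int(1-\xi_T)\,d\pi\le M_0/M. \tag{28}$$

Next we choose the range. For $2\le i\le n$, let $R_i=M^{4L}r_i=M^{-2}r_{i-1}$ and $u^i=u*\varphi_{r_i}$, and put
$$g_i=(S_i-S_{i-1})|\nabla u|,\qquad J_i(t,z)=R_i^{-2}J(\nabla u^i;B(z,50R_i)).$$
Let $\beta_\varrho$ be the normalized indicator function of $B_\varrho$. The kernels $\varphi_{r_i}*\beta_{50R_i}*\varphi_{r_{i-1}}$ and $\varphi_{r_{i-1}}$ differ by $O(M^{-2})$ in $L^1$. So Jensen's inequality gives
$$\iint J_i=C\iint\big(\Psi(\nabla u^i)-\Psi(\nabla u^i*\beta_{50R_i})\big)\le C\iint\big(\Psi(\nabla u^i)-\Psi(\nabla u^{i-1})\big)+C'M^{-2}M_0 .$$
Summing over $i$, we find an index with $\iint(g_i+J_i)\lesssim M_0\eta/M$. Fix it, write $R=R_i$, and let $Z_t$ be the measure-preserving flow of $u^i*\beta_R$.

Call $x$ *regular* if $\operatorname{dist}(x,\Sigma)>60R$ and, with $B_t=B(Z_t(x),60R)$,
$$\int J_i(t,Z_t(x))\,dt\le\eta,\qquad\iint_{B_t}g_i\le\frac\eta2R^2,\qquad\iint_{B_t}|\nabla u|\le MR^2 .$$
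By Chebyshev's inequality, the regular points form a set $\mathcal G$ of measure at least $1/2-CM_0/M$. We claim that for each of them
$$\int1_{B(Z_T(x),R)}(\gamma(T))\,\xi_T\,d\pi\le2R^2/M. \tag{29}$$

The function $\mu(t)=\int1_{B(Z_t(x),50R)}(\gamma(t))\,\xi_t\,d\pi$ is continuous and vanishes initially. Let $t_*$ be the last time at which $\mu\le M^{-3}R^2$. If $t_*=T$, then (29) holds. Otherwise, for $t>t_*$ we have $\mu_{i-1}\ge M^{-3}R^2$ on $B_t$, and hence $S_{i-1}\le M^{-3}$ there. On $(t_*,T)$ we split
$$|\nabla u|=S_{i-1}|\nabla u|+g_i+\nu^{-1}\sum_{j\ge i}S_j\mu_j|\nabla u| .$$

By (27), the curves that lie in $B(Z_{t_*}(x),50R)$ at time $t_*$ contribute at most $M\mu(t_*)\le M^{-2}R^2$ to the integral of the last term. Together with the first two terms, this contribution has integral at most $\eta R^2$ over $B_t$. Again by (27), the integral of the remainder over any set $U$ is at most $M$ times the mass of the other curves that come within $r_i$ of $U$.

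Restrict $\pi$ to these other curves, pass to the frame of $Z_t(x)$, and take $R$ as the unit of length. Convolving the splitting with $\varphi_{r_i}$ gives (H3) for $u^i$. Hypothesis (H1) holds because $x$ is regular. Hypothesis (H2) holds because $R^{-3}(r+2r_iMR^2)\le M^{2-4L}$. Proposition 1 on $(t_*,T)$ now yields (29).

Finally, let $\psi=1_{Z_T(\mathcal G)}*\beta_R$, so that $0\le\psi\le1$. Integrating (29) over $\mathcal G$ and using (28), we get $\int\psi(\gamma(T))\,d\pi\lesssim M_0/M$. For the added trajectories this says $\int_{\phi_T(\Sigma)}\psi\lesssim M_0/M$. Since $\int\psi=|\mathcal G|$, it follows that $\int_{\phi_T(\Sigma)^c}(1-\psi)\lesssim M_0/M$. Therefore
$$\pi\{\gamma(T)\notin\phi_T(\Sigma)\}\le\int\psi(\gamma(T))\,d\pi+2\int_{\phi_T(\Sigma)^c}(1-\psi)\lesssim\frac{M_0}M .\qquad∎$$

*Proof of Theorem 1.* Let $u$ be a spatial mollification of $u_1$ with $\|u-u_1\|_{L^1(L^1)}\le r$, and let $\phi$ be its flow. Let $\pi$ be a path measure with densities at most $1$ that is concentrated on integral curves of $u_1$ or of $u_2$. Then $\iint|\dot\gamma-u(\gamma)|\,dt\,d\pi\le2r$. Lemma 7, applied backward from time $t$, bounds the mass of
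$$\{\gamma(t)\in\Sigma,\ \phi_t(\gamma(0))\notin\Sigma\}.$$
Averaging over all horizontal and vertical strips $\Sigma$, we obtain
$$\int|\gamma(t)-\phi_t(\gamma(0))|\,d\pi\le C_\theta(1+\|\nabla u_1\|_1)|\log r|^{-\theta}. \tag{30}$$
The statement on flows follows by the triangle inequality.

The function $(1+\rho_i)/2$ is a nonnegative bounded solution of the continuity equation with the integrable field $u_i$. By the superposition principle [3, Theorem 3.4], every such solution is the family of time marginals of a measure on integral curves. So (30) bounds the $W^{-1,1}$ distance from each $\rho_i(t)$ to $\bar\rho\circ\phi_t^{-1}$. ∎

*Proof of Theorem 2.* We may assume that $M_0=1+\|\nabla u\|_1\le|\log\varepsilon|$. For $|y|\le\varepsilon$, consider the curves $\gamma(t)=\phi_t(x)+ty/T$ with $x\in\Sigma$, weighted by Lebesgue measure. They satisfy the hypotheses of Lemma 7 with $r=\varepsilon M_0$. Hence
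$$\big|(\phi_T(\Sigma)+y)\setminus\phi_T(\Sigma)\big|\le C_\theta M_0|\log\varepsilon|^{-\theta}.$$
If the flow mixes to scale $\varepsilon$, the average of the left-hand side over $y\in B_\varepsilon$ is at least $\kappa_0/2$. Thus $M_0\ge c|\log\varepsilon|^\theta$, which gives the claim for small $\varepsilon$. ∎

## References

[1] G. Alberti. Rank one property for derivatives of functions with bounded variation. *Proc. Roy. Soc. Edinburgh Sect. A* 123 (1993), 239–274.

[2] L. Ambrosio. Transport equation and Cauchy problem for BV vector fields. *Invent. Math.* 158 (2004), 227–260.

[3] L. Ambrosio and G. Crippa. Continuity equations and ODE flows with non-smooth velocity. *Proc. Roy. Soc. Edinburgh Sect. A* 144 (2014), 1191–1244.

[4] A. Bou-Rabee and W. Cooperman. Superexponential mixing with shears and rotations. arXiv:2612.03858.

[5] A. Bressan. A lemma and a conjecture on the cost of rearrangements. *Rend. Sem. Mat. Univ. Padova* 110 (2003), 97–102.

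[6] W. Cooperman. Exponential mixing by shear flows. *SIAM J. Math. Anal.* 55 (2023), 7513–7528.

[7] G. Crippa and C. De Lellis. Estimates and regularity results for the DiPerna–Lions flow. *J. Reine Angew. Math.* 616 (2008), 15–46.

[8] R. J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. *Invent. Math.* 98 (1989), 511–547.

[9] M. Hadžić, A. Seeger, C. K. Smart and B. Street. Singular integrals and a problem on mixing flows. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 35 (2018), 921–943.

[10] L. Huysmans and A. R. Said. Mixing estimates for passive scalar transport by BV vector fields. arXiv:2504.03023.

[11] P.-E. Jabin. Differential equations with singular fields. *J. Math. Pures Appl.* 94 (2010), 597–621.

[12] C. Seis. A quantitative theory for the continuity equation. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 34 (2017), 1837–1850.
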